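\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\tr}{tr}
\newcommand{\dg}{\widehat{\deg}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\kk}{\mathbf{k}}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{exems}[theo]{Examples}

\begin{document}
\title[Slopes and lattice points]{Slopes and lattice points: a converse to Minkowski's theorem for arbitrary norms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11H06 (11P21, 14G40, 52A23, 52C07)}
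\keywords{Adelic vector bundle, slopes, reverse Minkowski theorem, lattice points, sections of convex bodies, Milman ellipsoid, exponential tilt}

\begin{abstract}
The volumes of the rational sections of a convex body $K\subseteq\R^n$ define a concave polygon. If $\log a_1\ge\cdots\ge\log a_n$ are its slopes, we prove that $K$ contains at most $\prod_i(1+Ca_i)$ lattice points, where $C$ is an absolute constant. With $C=1$ the product is the exact count for lattice boxes and for dilated unimodular simplices. The same bound holds for adelic vector bundles with arbitrary norms over a number field, with a constant depending only on the field. The proof rests on a structural strengthening of the reverse Minkowski theorem of Regev and Stephens-Davidowitz: in a Euclidean lattice of non-positive maximal slope, every set of diameter $r$ has a proportion at least $e^{-Cr^2}$ of its points in one affine subspace of at most half the dimension.
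\end{abstract}
\maketitle

\section{Introduction}
This article compares the number of small vectors of a normed lattice with its slopes, with constants that do not depend on the rank.

A vector bundle with slopes $\mu_1\ge\cdots\ge\mu_n$ on a projective curve has at most $\sum_i\max(0,1+\mu_i)$ independent sections. Each slope contributes what a line bundle could contribute, and very negative slopes contribute nothing. In arithmetic, the bundle becomes a lattice $L$ of rank $n$ together with a convex body $K$, and the sections become the points of $K\cap L$. \'E.~Gaudron~\cite{Ga} extended the slope formalism of J.-B.~Bost to this non-Hermitian setting, measuring a subbundle by the volume of its unit ball. When $K$ is symmetric, Minkowski's theorem says that a rational section of large volume forces many lattice points. The converse is harder. Estimates that go through successive minima~\cite{GS,He,Ch} recover $\log\#(K\cap L)$ from the volumes of the sections only up to an error of order $n\log n$, and an error of the same order comes from replacing $K$ by its John ellipsoid.

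For Euclidean balls, a converse was conjectured by D.~Dadush, studied by D.~Dadush \& O.~Regev~\cite{DR}, and proved by O.~Regev \& N.~Stephens-Davidowitz~\cite{RS}: if all sublattices of $L$ have covolume at least $1$, a ball of radius $r\ge1$ contains at most $\exp(O(r^2\log^2 2n))$ points of $L$. B.~Letwin, V.~Reis \& T.~Rothvoss~\cite{LRR} have recently approached this theorem through strongly log-concave densities, with dimension-free constants. Combined with Milman's ellipsoid, as in~\cite{RR}, Euclidean estimates of this kind apply to any convex body, at the cost of a factor exponential in $n$ (Proposition~\ref{coarse} below). They then say nothing about a body with fewer than $2^n$ lattice points. The question of a sharper converse for general bodies is raised in~\cite[\S~9]{DR}.

We prove the analogue of the geometric inequality. Let $\log a_1\ge\cdots\ge\log a_n$ be the slopes of the polygon formed with the logarithms of the volumes of the rational sections of $K$. Then (Theorem~\ref{main})
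\begin{equation}\label{intro1}
\#(K\cap L)\le\prod_{i=1}^{n}(1+Ca_i)
\end{equation}
for an absolute constant $C$ and for every convex body, symmetric or not. For the simplex $\{x_i\ge0,\ \sum x_i\le m\}$ one has $a_i=m/i$, and the number of lattice points is exactly $\prod_i(1+a_i)$. The same is true of boxes. So only the value of $C$ can be improved in these cases. In the terms of~\cite{Ga}, inequality~\eqref{intro1} gives
\begin{equation}\label{intro2}
\widehat h^0(\overline E)\le[\kk:\Q]\sum_{i=1}^n\log\Bigl(1+C_\kk\,\frac{e^{\widehat\mu_i(\overline E)}}{\sqrt i}\Bigr)
\end{equation}
for every adelic vector bundle over a number field $\kk$ (Theorem~\ref{adelic}). Neither the Banach--Mazur distance nor the volume ratio of $\overline E$ appears.

The proof starts with the Euclidean case, where counting the points is not enough and we have to locate them. Suppose that all sublattices have covolume at least $1$. We show that any subset of $L$ of diameter $r$ has a proportion at least $(k/2n)^{O(r^2)}$ of its points in one affine subspace of dimension less than $k$, for every $k\le n$ (Theorem~\ref{euclid}). This is how the sparse vectors of $\Z^n$ behave. The case $k=1$ is the reverse Minkowski theorem with its optimal exponent, which we do not claim as new (see~\cite{LRR}). The contribution here is the range of intermediate $k$. It also explains the logarithm in that theorem: for any Euclidean lattice, $\log n$ can be replaced by a sum with one term for each dyadic range of ranks, the term measuring the densest sublattice in that range.

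The method is to tilt a probability measure on $L$ by the exponential of a linear form. The covariance of the tilted measure is the differential of its barycentre, so it is controlled on average by a volume. This idea is borrowed from B.~Klartag~\cite{Kl}. We bound the volume arithmetically. As in Maurey's empirical method, each barycentre is close to an average of a few lattice points, and there are few such averages. Some tilt therefore has very small covariance. We change the norm accordingly, divide by the sublattice that has become dense, and start again. Both the losses of mass and the losses of rank form convergent series.

Apart from classical results of convexity and of the geometry of numbers, the proofs are complete. The one form of the reverse Minkowski theorem that we use is proved in the appendix. We make no attempt to optimise the constants.

\tableofcontents

\section{Preliminaries}
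The letters $c,C,c_1,c_2,\dots$ denote absolute constants.

\subsection{Lattices and degrees}
Let $L$ be a free abelian group of rank $n$ and $V:=L\otimes\R$. A subspace $U\subseteq V$ is \emph{rational} if it is spanned by $L\cap U$. We write $L/U$ for the image of $L$ in $V/U$. A \emph{flat} is a translate of a rational subspace by a point of $L$. After choosing an origin in $L$, we regard a flat as the space of a lattice of smaller rank. The Haar measure $\vol_U$ on $U$, and on its translates, is normalised so that $L\cap U$ has covolume $1$.

Suppose that $V$ is Euclidean. The \emph{degree} and, for $U\neq0$, the \emph{slope} of a rational subspace are
\[
\dg U:=-\log\covol(L\cap U),\qquad \widehat\mu(U):=\frac{\dg U}{\dim U},
\]
where the covolume is Euclidean and $\dg 0=0$. Multiplying the norm by $t$ subtracts $(\dim U)\log t$ from the degree. Only finitely many $U$ have degree above a given number, so that
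\[
\dg_+L:=\max_U\dg U\ge0
\]
is well defined. We call $L$ \emph{sparse} if $\dg_+L=0$, that is, if its maximal slope is non-positive. Sublattices of a sparse lattice are sparse, and its non-zero vectors have norm at least $1$. Degrees are additive in exact sequences. Hence, \emph{if $U$ has maximal degree, then $L/U$ with the quotient norm and the dual of $L\cap U$ are both sparse.}

\begin{prop}\label{theta}
In a Euclidean lattice of rank $n$, a ball of radius $r$ with arbitrary centre contains at most $2^{n/2}\exp(\dg_+L+\pi r^2)$ lattice points.
\end{prop}

Up to the numerical constants, this belongs to the circle of results of~\cite{RS,LRR}. A short proof is given in the appendix.

\subsection{Convex bodies}
A \emph{convex body} is a compact convex set with non-empty interior. For a non-empty compact convex set $K\subseteq V$ and a rational subspace $U$, put
\[
v_K(U):=\max_{x\in V}\vol_U\bigl(K\cap(x+U)\bigr).
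\]
Thus $v_K(0)=1$. If $K=-K$, the maximum is attained at $x=0$, by the Brunn--Minkowski inequality.

We use two inequalities of Rogers \& Shephard~\cite{RoSh1,RoSh2}. For a convex body $K$, with $p:V\to V/U$ the projection,
\begin{equation}\label{RoSh}
\vol(K-K)\le4^n\vol(K),\qquad v_K(U)\,\vol_{V/U}(pK)\le2^n\vol_V(K).
\end{equation}
We also use Milman's theorem (\cite{Mi}; see~\cite[Chapter~7]{Pi}). There is a constant $c_0$ with the following property. For every symmetric convex body $K_0\subseteq V$, there is a Euclidean structure on $V$, with unit ball $B$, such that each of $K_0$ and its polar $K_0^\circ$ is covered by at most $c_0^n$ translates of $B$, and $B$ is covered by at most $c_0^n$ translates of either of them.

\begin{lemma}\label{milman}
There is $c_1\ge1$ such that, for every convex body $K\subseteq V$, some Euclidean structure on $V$, with unit ball $B$, has the following properties.
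\begin{enumerate}
\item[(i)] $K$ is covered by at most $c_1^n$ translates of $B$.
\item[(ii)] $\vol(B\cap(K-K)^\circ)\ge c_1^{-n}\vol(B)$.
\item[(iii)] For every rational $U$, we have $\dg U-\frac{\dim U}{2}\log n\le\log v_K(U)+n\log c_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Milman's theorem to $K_0:=K-K$. This gives (i). It also gives (ii), since among the translates of $K_0^\circ$ the centred one meets $B$ in the largest volume.

The function $y\mapsto\vol(K\cap(y-K))$ is supported on $2K$ and has integral $\vol(K)^2$. So a translate of $K$ contains a symmetric convex body $K'$ of volume at least $2^{-n}\vol(K)$, and $K'\subseteq K_0$. By~\eqref{RoSh}, a maximal family of disjoint translates of $\frac12K'$ centred in $K_0$ has at most $\vol(2K_0)/\vol(\frac12K')\le32^n$ members. The translates of $K'$ with the same centres cover $K_0$. Hence $B$ is covered by at most $(32c_0)^n$ translates of $K$. As $B\cap U$ contains a cube of side $n^{-1/2}$, we get
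\[
n^{-(\dim U)/2}\,e^{\dg U}\le\vol_U(B\cap U)\le(32c_0)^n\,v_K(U).\qedhere
\]
\end{proof}

\begin{prop}\label{coarse}
There is $c_2\ge1$ such that every non-empty compact convex set $K\subseteq V$ satisfies $\#(K\cap L)\le c_2^n\max_Uv_K(U)$.
\end{prop}

\begin{proof}
We may assume that $K\cap L$ has at least two points and, after restricting to the flat that they span, that $K$ is a convex body. Multiply the norm of Lemma~\ref{milman} by $\sqrt n$. Then $e^{\dg_+L}\le c_1^n\max_Uv_K(U)$, and $K$ is covered by at most $c_1^n$ balls of radius $\sqrt n$. Apply Proposition~\ref{theta}.
\end{proof}

\subsection{Exponential tilts}\label{tilts}
All measures on lattices below are probability measures with finite support. Let $\nu$ be such a measure in a Euclidean space $V$. For $\xi\in V$, put
\[
\Lambda(\xi):=\log\sum_x\nu(x)e^{\langle\xi,x\rangle},\qquad\nu_\xi(x):=\nu(x)e^{\langle\xi,x\rangle-\Lambda(\xi)}.
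\]
The barycentre of $\nu_\xi$ is $b(\xi)=\nabla\Lambda(\xi)$, and its covariance operator is $\Sigma(\xi)=\nabla^2\Lambda(\xi)$. For $\tau>0$, the map
\[
T_\tau(\xi):=\xi+\tau b(\xi)
\]
is the gradient of the strongly convex function $\frac12|\xi|^2+\tau\Lambda(\xi)$. It is therefore a diffeomorphism of $V$, and
\begin{equation}\label{jac}
\vol(T_\tau\Omega)=\int_\Omega\det\bigl(I+\tau\Sigma(\xi)\bigr)\,\mathrm d\xi
\end{equation}
for every compact set $\Omega$. The \emph{cost} of the tilt is the number
\[
w(\xi):=\langle\xi,b(\xi)-b(0)\rangle\ge0.
\]

\begin{lemma}\label{mass}
If $\nu_\xi(A)\ge\frac12$, then $\nu(A)\ge\frac14e^{-2w(\xi)}$.
\end{lemma}

\begin{proof}
By convexity, $\Lambda(\xi)\ge\langle\xi,b(0)\rangle$. The log-sum inequality, applied on $A$ and on its complement, then gives
\[
w(\xi)\ge\sum_x\nu_\xi(x)\log\frac{\nu_\xi(x)}{\nu(x)}\ge\nu_\xi(A)\log\frac1{\nu(A)}-\log2.\qedhere
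\]
\end{proof}

\section{Concentration on flats in the Euclidean case}
The aim of this section is the following statement.

\begin{theo}\label{euclid}
There is an absolute constant $c$ with the following properties. Let $L$ be a Euclidean lattice of rank $n\ge1$ and $S\subseteq L$ a non-empty set of diameter at most $r$.
\begin{enumerate}
\item[1)] Suppose that $L$ is sparse. For every probability measure $\nu$ on $S$ and every $k\in\{1,\dots,n\}$, there is a flat $F$ with
\[
\dim F<k\qquad\text{and}\qquad\nu(F)\ge\Bigl(\frac k{2n}\Bigr)^{cr^2}.
\]
\item[2)] Let $L$ be arbitrary. For integers $0\le j\le\log_2n$, put
\[
\beta_j:=\max\bigl\{e^{2\widehat\mu(U)}\,;\ U\text{ rational},\ 2^j\le\dim U<2^{j+1}\bigr\}.
\]
Then $\log\#S\le cr^2\sum_j\beta_j$.
\end{enumerate}
\end{theo}

\subsection{Two preparatory lemmas}
The first lemma turns a tilt of small covariance into a set of small diameter in a sparse quotient. In both lemmas, $n$ is only an upper bound for the rank.

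\begin{lemma}\label{renorm}
Let $L$ be a Euclidean lattice of rank at most $n$ and $\nu$ a measure on $L$. Let $\xi\in V$, $\tau>0$ and $\gamma>0$ satisfy
\[
\dg_+L+\tfrac12\log\det\bigl(I+\tau\Sigma(\xi)\bigr)\le\gamma n.
\]
Then, for every $\Gamma>1$, there exist
\begin{enumerate}
\item[(i)] a rational subspace $U$ with $\dim U\le\gamma n/\log\Gamma$,
\item[(ii)] a Euclidean norm on $V/U$ for which $L/U$ is sparse,
\item[(iii)] a subset $A$ of the support of $\nu$, with $\nu(A)\ge\frac14e^{-2w(\xi)}$, whose image in $L/U$ has squared diameter at most $8\Gamma^2n/\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Sigma=\Sigma(\xi)$ and consider the Euclidean structure
\[
q(x):=\Gamma^2\bigl\langle(I+\tau\Sigma)^{-1}x,x\bigr\rangle.
\]
The eigenvalues of $(I+\tau\Sigma)^{-1}$ are at most $1$. So the restriction of $q$ to a subspace of dimension $k$ has determinant at least $\Gamma^{2k}\det(I+\tau\Sigma)^{-1}$ in an orthonormal basis. A rational subspace of dimension $k$ therefore has $q$-degree at most $\gamma n-k\log\Gamma$. Let $U$ have maximal $q$-degree. That degree is non-negative, which gives (i). The quotient norm induced by $q$ gives (ii).

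Under $\nu_\xi$, the mean of $q(x-b(\xi))$ is $\Gamma^2\tr((I+\tau\Sigma)^{-1}\Sigma)\le\Gamma^2n/\tau$. Let $A$ be the set of points of the support where $q(x-b(\xi))\le2\Gamma^2n/\tau$. Then $\nu_\xi(A)\ge\frac12$, and Lemma~\ref{mass} gives (iii).
\end{proof}

The second lemma produces the tilt. It is here that the group structure of $L$ is used.

\begin{lemma}\label{collapse}
Let $L$ be a non-zero sparse lattice of rank at most $n$. Let $s>0$ and $R\ge1$ satisfy $Rs\le1$. Let $\nu$ be a measure on $L$ whose support has squared diameter at most $sn$. Then there is $\xi\in V$ such that
\[
w(\xi)\le\frac{R^2sn}4\qquad\text{and}\qquad\det\Bigl(I+\frac{\sqrt R}s\,\Sigma(\xi)\Bigr)\le e^{40n}.
\]
\end{lemma}

\begin{proof}
Let $\omega$ be the volume of a ball of radius $R\sqrt n$ in $V$, and consider the compact set
\[
\Omega:=\Bigl\{\xi\in V\,;\ \Bigl|\xi+\frac{b(\xi)-b(0)}s\Bigr|\le R\sqrt n\Bigr\}.
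\]
The two vectors in this sum have scalar product $w(\xi)/s\ge0$. Hence, for $\xi\in\Omega$,
\begin{equation}\label{omega}
|\xi|\le R\sqrt n,\qquad|b(\xi)-b(0)|\le Rs\sqrt n,\qquad w(\xi)\le R^2sn/4.
\end{equation}
The bound on the diameter gives $\tr\Sigma(\xi)\le sn$ for all $\xi$, and so $\det(I+\Sigma(\xi)/s)\le e^n$. Since $T_{1/s}\Omega$ is a ball of radius $R\sqrt n$, formula~\eqref{jac} yields
\begin{equation}\label{volomega}
\vol(\Omega)\ge e^{-n}\omega.
\end{equation}

Put $m:=\lceil1/(Rs)\rceil$, so that $1\le mRs\le2$. Let $\xi\in\Omega$. A sum of $m$ independent points with law $\nu_\xi$ lies in $L$. Its mean is $mb(\xi)$, and its mean squared distance to $mb(\xi)$ is at most $msn$. So there is $y_\xi\in L$ with
\begin{equation}\label{maurey}
|y_\xi-mb(\xi)|\le\sqrt{msn}\le\sqrt{2n}.
\end{equation}
By~\eqref{omega}, we have $|y_\xi-mb(0)|\le(2+\sqrt2)\sqrt n$. Proposition~\ref{theta} shows that $y_\xi$ takes at most
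\[
2^{n/2}e^{\pi(2+\sqrt2)^2n}\le e^{38n}
\]
values as $\xi$ runs through $\Omega$.

Now put $\tau:=\sqrt R/s$. By~\eqref{omega}, \eqref{maurey} and $1/m\le Rs$,
\[
\Bigl|T_\tau(\xi)-\frac\tau my_\xi\Bigr|\le R\sqrt n+\tau\sqrt{sn/m}\le2R\sqrt n.
\]
Thus $T_\tau\Omega$ is covered by at most $e^{38n}$ balls of radius $2R\sqrt n$, and has volume at most $e^{38n}2^n\omega$. By~\eqref{jac} and~\eqref{volomega}, the mean of $\det(I+\tau\Sigma(\xi))$ over $\Omega$ is at most $e^{40n}$. Any point of $\Omega$ where the determinant does not exceed its mean will do.
\end{proof}

\subsection{Halving the dimension}

\begin{prop}\label{half}
There is $c_3$ with the following property. Let $L$ be a sparse lattice of rank $n\ge1$ and $\nu$ a measure on $L$ whose support has diameter at most $r$. Then some flat $F$ satisfies
\[
\dim F\le n/2\qquad\text{and}\qquad\nu(F)\ge e^{-c_3r^2}.
\]
\end{prop}

\begin{proof}
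We may assume $r>0$. Put $R_0:=e^{10560}$, $s_0:=r^2/n$ and $c_3:=2R_0^2$. If $R_0s_0>1$, then $n<R_0r^2$. By Proposition~\ref{theta}, the support then has at most $2^{n/2}e^{\pi r^2}\le e^{c_3r^2}$ points, and we take for $F$ the heaviest one.

Suppose that $R_0s_0\le1$, and define
\[
R_{j+1}:=R_j^{33/32},\qquad s_{j+1}:=R_j^{-1/8}s_j.
\]
These sequences satisfy
\begin{equation}\label{seq}
R_js_j\le1,\qquad R_{j+1}^2s_{j+1}\le\tfrac12R_j^2s_j,\qquad\sum_{j\ge0}\frac{160}{\log R_j}=\frac{160\cdot33}{10560}=\frac12.
\end{equation}

We construct rational subspaces $0=U_0\subseteq U_1\subseteq\cdots$, norms making the lattices $L/U_j$ sparse, and sets $A_0\supseteq A_1\supseteq\cdots$ of positive mass, so that the image of $A_j$ in $L/U_j$ has squared diameter at most $s_jn$. At the start, $A_0$ is the support of $\nu$ and the norm is the given one. We stop as soon as the image of $A_j$ is a single point.

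If it is not, then $s_jn\ge1$, because $L/U_j$ is sparse. Condition $\nu$ on $A_j$ and push it forward to $L/U_j$. To this measure apply Lemma~\ref{collapse} with $(R,s)=(R_j,s_j)$, and then Lemma~\ref{renorm} with
\[
\tau=\sqrt{R_j}/s_j,\qquad\gamma=20,\qquad\Gamma=R_j^{1/8}.
\]
Taking inverse images, we obtain $U_{j+1}\supseteq U_j$, a norm making $L/U_{j+1}$ sparse, and $A_{j+1}\subseteq A_j$, with
\[
\dim U_{j+1}-\dim U_j\le\frac{160\,n}{\log R_j},\qquad
\frac{\nu(A_{j+1})}{\nu(A_j)}\ge\frac14e^{-R_j^2s_jn/2}\ge e^{-R_j^2s_jn}.
\]
The last inequality uses $s_jn\ge1$. The image of $A_{j+1}$ has squared diameter at most $8R_j^{-1/4}s_jn\le s_{j+1}n$, as required.

Since $s_j\to0$, the process stops at some index $J$. The set $A_J$ then lies in a flat of direction $U_J$. By~\eqref{seq}, we have $\dim U_J\le n/2$ and $\nu(A_J)\ge e^{-2R_0^2s_0n}=e^{-c_3r^2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{euclid}]
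1) Apply Proposition~\ref{half}, condition $\nu$ on the flat obtained, and repeat inside this flat with the original norm. The lattice remains sparse and the diameter does not increase. After at most $\lfloor\log_2(2n/k)\rfloor$ steps the dimension is less than $k$. So any $c\ge c_3/\log2$ works.

2) Let $F$ be a flat of dimension $d\ge1$ that meets $S$, and let $2^j\le d<2^{j+1}$. Put $\beta:=\beta_j+\beta_{j-1}$, with $\beta_{-1}:=0$, and multiply the norm by $\sqrt\beta$. In the direction of $F$, every rational subspace of dimension at least $d/2$ now has non-positive degree. So the maximal degree there is attained by a subspace $U$ of dimension less than $d/2$, possibly $0$. The quotient by $U$ is sparse. Apply Proposition~\ref{half} to the image in this quotient of the uniform measure on $S\cap F$. We get a flat $F'\subseteq F$ with
\[
\dim F'\le\frac{3d}4,\qquad\#(S\cap F')\ge e^{-c_3(\beta_j+\beta_{j-1})r^2}\,\#(S\cap F).
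\]
Iterate, starting from $V$, until the flat is a point. As $(3/4)^3<1/2$, each value of $j$ occurs at most three times. Therefore $\log\#S\le6c_3r^2\sum_j\beta_j$.
\end{proof}

\begin{coro}\label{gauss}
With the notation of Theorem~\ref{euclid}, if $\pi t\ge12c\sum_j\beta_j$, then $\sum_{x\in L}e^{-\pi t|x|^2}\le\frac32$.
\end{coro}

\begin{proof}
The sum equals $\int_0^\infty\pi te^{-\pi tu}\,\#\{x\in L\,;\,|x|^2\le u\}\,\mathrm du$, and the cardinality is at most $\exp(4cu\sum_j\beta_j)\le e^{\pi tu/3}$.
\end{proof}

\begin{rema}
For a sparse lattice, $\sum_j\beta_j\le\log_2(2n)$, and $\Z^n$ has all $\beta_j$ equal to $1$. If instead $\widehat\mu(U)\le-\varepsilon\log(n/\dim U)$ for some $\varepsilon>0$ and all $U\ne0$, the sum is bounded in terms of $\varepsilon$ alone. The logarithm in the reverse Minkowski theorem is thus needed only when there are dense sublattices in many dyadic ranges of ranks.
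\end{rema}

\begin{rema}
Part 1) of Theorem~\ref{euclid} is optimal up to the value of $c$. Let $n=m\ell$ and $S:=\{e_1,\dots,e_\ell\}^m\subseteq(\Z^\ell)^m$, where $(e_i)$ is the canonical basis of $\Z^\ell$. One can take $r^2=2m$. Project a flat of dimension at most $k$ on the first factor and continue in the fibres. This shows that it contains at most $\prod_{i=1}^m(1+k_i)$ points of $S$, for some integers $k_i\ge0$ with $\sum k_i\le k$. Its proportion of $S$ is therefore at most $((m+k)/n)^m$, which is at most $(2k/n)^{r^2/2}$ when $k\ge m$.
\end{rema}

\section{Slopes of a convex body and lattice points}
In this section $L$ has rank $n\ge1$ and carries no Euclidean structure in advance.

\subsection{The polygon of sections}
Let $K\subseteq V$ be a convex body. Comparison with a Euclidean ball shows that only finitely many rational $U$ have $v_K(U)$ above a given positive number.

\begin{defi}
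The \emph{polygon} of $K$ is the least concave function $P_K:[0,n]\to\R$ such that $P_K(\dim U)\ge\log v_K(U)$ for every rational $U$. For $1\le i\le n$, we put
\[
a_i=a_i(K):=\exp\bigl(P_K(i)-P_K(i-1)\bigr).
\]
\end{defi}

We have $a_1\ge\cdots\ge a_n$ and $a_1\cdots a_n=\vol_V(K)$. Moreover $v_K(U)\le a_1\cdots a_{\dim U}$, and each vertex of the polygon comes from a subspace. Consequently, for $\rho>0$,
\begin{equation}\label{legendre}
\max_U\ \rho^{\dim U}v_K(U)=\prod_{i=1}^n\max(1,\rho a_i).
\end{equation}

\begin{theo}\label{main}
There is an absolute constant $C$ such that, for every lattice $L$ of rank $n$ and every convex body $K\subseteq L\otimes\R$,
\[
\#(K\cap L)\le\prod_{i=1}^n\bigl(1+Ca_i(K)\bigr).
\]
\end{theo}

For symmetric $K$, the theorem of Minkowski and van der Corput gives $\#(K\cap L)\ge2^{-\dim U}v_K(U)$ for all $U$. By~\eqref{legendre}, this reads $\#(K\cap L)\ge\prod_i\max(1,a_i/2)$. Theorem~\ref{main} is a converse to that inequality.

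\begin{exems}
Let $L=\Z^n$. A rational subspace $U$ of dimension $k$ projects injectively onto some coordinate subspace of dimension $k$, and $L\cap U$ is sent into $\Z^k$. So $v_K(U)$ is at most the Lebesgue volume of the corresponding projection of $K$. In the three cases below, the coordinate projections are also sections.
\begin{enumerate}
\item[a)] For the box $\prod_i[0,\ell_i]$, with integers $\ell_1\ge\cdots\ge\ell_n\ge1$, we have $a_i=\ell_i$. It contains $\prod_i(1+a_i)$ lattice points.
\item[b)] For the simplex $\{x_i\ge0,\ \sum x_i\le m\}$, with $m\ge1$ an integer, we have $a_i=m/i$. It contains $\binom{n+m}n=\prod_i(1+a_i)$ lattice points.
\item[c)] For $\{\sum|x_i|\le m\}$, with $1\le m\le n$, we have $a_i=2m/i$. Theorem~\ref{main} gives the correct order $m\log(2n/m)$ for $\log\#(K\cap L)$. Proposition~\ref{coarse} gives only $O(n)$, and the bounds by successive minima of~\cite{He,To} give $O(n\log 2m)$.
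\end{enumerate}
\end{exems}

\subsection{Volume and concentration on flats}
The next proposition carries Proposition~\ref{half} over to arbitrary convex sets. Its hypothesis involves only the total volume.

\begin{prop}\label{slice}
There is $c_4$ with the following property. Let $K\subseteq V$ be a compact convex set with $\vol_V(K)\le t^n$, where $t>0$, and let $\nu$ be a probability measure on $K\cap L$. Then some flat $F\ne V$ satisfies
\[
\nu(F)\ge(1+c_4t)^{-\codim F}.
\]
\end{prop}

\begin{proof}
We argue by induction on $n$. We may assume that the support of $\nu$ lies in no proper flat. Then $K$ contains a lattice simplex, so it is a convex body and $t^n\ge1/n!$. In particular $tn\ge1$.

Suppose that some rational $U\ne0,V$ satisfies $\vol_{V/U}(pK)\le t^{\codim U}$. Then we apply the induction hypothesis to $pK$ and to the image of $\nu$, and take the inverse image of the flat obtained. If there is no such $U$, then~\eqref{RoSh} gives
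\begin{equation}\label{sections}
v_K(U)\le2^nt^{\dim U}\qquad\text{for every rational }U,
\end{equation}
which we assume from now on. If $t\ge1$, Proposition~\ref{coarse} provides a point of mass at least $(2c_2t)^{-n}$, which is enough if $c_4\ge2c_2$.

Suppose that $t<1$. Give $V$ the Euclidean structure of Lemma~\ref{milman}, and put
\[
\Omega:=tn\,\bigl(B\cap(K-K)^\circ\bigr).
\]
All barycentres $b(\xi)$ lie in $K$. Hence $w(\xi)\le tn$ on $\Omega$, and $T_{tn}\Omega\subseteq tn(B+K)$. By Lemma~\ref{milman}~(i), $\vol(B+K)\le(2c_1)^n\vol(B)$. With (ii) and~\eqref{jac}, this yields $\xi\in\Omega$ such that
\[
\det\bigl(I+tn\,\Sigma(\xi)\bigr)\le(2c_1^2)^n.
\]

Now multiply the norm by $t\sqrt n$. By Lemma~\ref{milman}~(iii) and~\eqref{sections}, the new norm satisfies $\dg_+L\le n\log(2c_1)$. The measure $\nu_\xi$ is still a tilt of $\nu$, with the same cost, and its covariance operator becomes $t^2n\,\Sigma(\xi)$. So Lemma~\ref{renorm} applies with
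\[
\tau=1/t,\qquad\gamma=\log(2c_1)+\tfrac12\log(2c_1^2),\qquad\Gamma=e^{2\gamma}.
\]
It gives a subspace $U$ of dimension at most $n/2$ and a set $A$ with $\nu(A)\ge\frac14e^{-2tn}\ge e^{-4tn}$, whose image in the sparse lattice $L/U$ has squared diameter at most $8\Gamma^2tn$. Apply Proposition~\ref{half} to the image of $\nu$ conditioned on $A$, and take the inverse image in $V$. We obtain a flat $F$ with $\codim F\ge n/4$ and
\[
\nu(F)\ge e^{-c_5tn}\ge e^{-4c_5t\codim F},\qquad c_5:=4+8c_3\Gamma^2.
\]
Finally $e^{4c_5t}\le1+e^{4c_5}t$ for $t\le1$, by convexity. So $c_4:=\max(2c_2,e^{4c_5})$ works.
\end{proof}

\begin{rema}
In particular, let $\lambda>0$ and suppose that every flat of codimension $j\ge1$ contains a proportion less than $(1+\lambda)^{-j}$ of a non-empty finite set $S\subseteq\Z^n$. Then the convex hull of $S$ has volume at least $(\lambda/c_4)^n$, whereas a general lattice polytope may have volume $1/n!$. The statement is akin to the discrete slicing inequalities of~\cite{AHZ}. It differs in that the codimension is free, and in exchange the constant does not depend on $n$.
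\end{rema}

\subsection{Proof of Theorem~\ref{main}}
We may assume that $S:=K\cap L$ is not empty. Let $U$ maximise $v_K$, and put $u:=\dim U$ and $M:=v_K(U)$. The polygon attains its maximum at $u$, so
\[
M=a_1\cdots a_u,\qquad a_i\ge1\ \text{ for }i\le u,\qquad a_i\le1\ \text{ for }i>u.
\]
For $1\le k\le n-u$, put $g_k:=(a_{u+1}\cdots a_{u+k})^{1/k}$. This sequence is non-increasing. Let $p:V\to V/U$ be the projection.

We first show that every flat $F\subseteq V/U$ of dimension $k>u$, with direction $W/U$, satisfies
\begin{equation}\label{quot}
\vol_{W/U}(pK\cap F)\le(4g_k)^k.
\end{equation}
Let $z_0\in V/U$ be a point above which the fibre of $K$ has volume $M$. For $z\in pK\cap F$, the fibre above $(z+z_0)/2$ contains a homothetic copy of that fibre with ratio $\frac12$. All these new fibres lie in one translate of $W$. By Fubini's theorem,
\[
2^{-k}\vol_{W/U}(pK\cap F)\cdot2^{-u}M\le v_K(W)\le Mg_k^k,
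\]
and~\eqref{quot} follows.

Let $\nu$ be the image under $p$ of the uniform measure on $S$. Let $F\subseteq V/U$ be a flat of dimension $k>u$ with $\nu(F)>0$. By~\eqref{quot}, Proposition~\ref{slice} applies to $pK\cap F$ and to $\nu$ conditioned on $F$. It gives a flat $F'\subset F$ of dimension $k'<k$ with
\[
\frac{\nu(F')}{\nu(F)}\ge(1+4c_4g_k)^{-(k-k')}\ge\exp\Bigl(-4c_4\sum_{k'<j\le k}g_j\Bigr).
\]
Start from $V/U$ and repeat this step until reaching a flat $G$ of dimension at most $u$. By Carleman's inequality $\sum_jg_j\le e\sum_{i>u}a_i$, we get
\[
\nu(G)\ge\exp\Bigl(-4ec_4\sum_{i>u}a_i\Bigr).
\]
The flat $p^{-1}(G)$ has dimension at most $2u$. By Proposition~\ref{coarse}, applied in this flat, it contains at most $c_2^{2u}M$ points of $S$. Therefore
\[
\#S\le\prod_{i\le u}c_2^2a_i\cdot\prod_{i>u}e^{4ec_4a_i}.
\]
For $i>u$ we have $a_i\le1$, and so $e^{4ec_4a_i}\le1+e^{4ec_4}a_i$. The theorem follows with $C:=\max(c_2^2,e^{4ec_4})$.\qed

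\subsection{Comparison with a single section}
The question of~\cite[\S~9]{DR} is by how much $K$ must be dilated for the volume of one section to exceed $\#(K\cap L)$, with no other factor. Theorem~\ref{main} gives the following bound.

\begin{coro}\label{dilate}
There is an absolute constant $C'$ such that every convex body satisfies
\[
\#(K\cap L)\le\max_U\ (C'\sqrt n)^{\dim U}\,v_K(U).
\]
\end{coro}

\begin{proof}
We may assume that $K\cap L$ has at least two points and, after restricting to the flat that they span, that it lies in no proper flat.

We claim that $a_i\ge1/(ei)$. Let $k<i$ be the largest abscissa of a vertex of $P_K$ to the left of $i$, and let $U$ be a subspace giving this vertex. Then $a_i=a_{k+1}$. Choose $y,y'\in K\cap L$ with $y-y'\notin U$, and put $W:=U+\R(y-y')$. If $X$ is a largest section of $K$ parallel to $U$, then $K$ contains $\frac k{k+1}X+\frac1{k+1}[y,y']$. This set lies in a translate of $W$ and has volume at least $v_K(U)/(e(k+1))$. Hence $a_{k+1}\ge v_K(W)/v_K(U)\ge1/(ei)$.

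Put $C':=e(2e+C)$ and $\rho:=C'\sqrt n$. The ratio $(1+Ca_i)/\max(1,\rho a_i)$ is always at most $1+C/\rho$. For $i\le\lceil\sqrt n\rceil$ it is at most $(ei+C)/\rho\le1/e$. The product of the $n$ ratios is thus at most $\exp(Cn/\rho-\sqrt n)\le1$. We conclude by Theorem~\ref{main} and~\eqref{legendre}.
\end{proof}

\section{Adelic vector bundles over a number field}
Let $\kk$ be a number field of degree $D$. Let $\overline E$ be an adelic vector bundle of dimension $n\ge1$ over $\kk$ in the sense of~\cite{Ga}, the norms at the finite places being those of an $\mathcal O_\kk$-lattice $L\subseteq E$. Put $V:=E\otimes_\Q\R$, and let $K\subseteq V$ be the product of the unit balls at the archimedean places. It is a symmetric convex body, and we set
\[
\widehat h^0(\overline E):=\log\#(K\cap L).
\]
For a $\kk$-subspace $G\subseteq E$, the Euler--Poincar\'e characteristic of~\cite[\S~4]{Ga} is $\chi(\overline G)=\log v_K(G\otimes_\Q\R)$.

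\begin{theo}\label{adelic}
There is a constant $C_\kk$, depending only on $\kk$, with the following property. Let $\alpha_1\ge\cdots\ge\alpha_n>0$ be such that $\chi(\overline G)\le D\sum_{i\le\dim G}\log\alpha_i$ for every $\kk$-subspace $G$. Then
\[
\widehat h^0(\overline E)\le D\sum_{i=1}^n\log(1+C_\kk\alpha_i).
\]
In particular, after enlarging $C_\kk$, inequality~\eqref{intro2} holds for the normalised slopes $\widehat\mu_i(\overline E)$ of~\cite[\S~5]{Ga}.
\end{theo}

We have to compare $\Q$-subspaces with $\kk$-subspaces.

\begin{lemma}\label{saturate}
There is $\kappa\ge1$, depending only on $\kk$, such that for all $\rho>0$,
\[
\max_U\ \rho^{\dim U}v_K(U)\le\max_G\ (\kappa\rho)^{D\dim G}e^{\chi(\overline G)}.
\]
\end{lemma}

\begin{proof}
We first check that any two rational subspaces $U,U'$ satisfy
\begin{equation}\label{supermod}
v_K(U+U')\,v_K(U\cap U')\ge4^{-\dim(U+U')}\,v_K(U)\,v_K(U').
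\end{equation}
Put $N:=U\cap U'$. The images $X,X'$ of $K\cap U$ and $K\cap U'$ in $V/N$ have volumes at least $v_K(U)/v_K(N)$ and $v_K(U')/v_K(N)$. The lattice of $(U+U')/N$ contains the direct sum of those of $U/N$ and $U'/N$. So the volume of $X+X'$ is at least the product of these two numbers. Above each point of $\frac14(X+X')$, the fibre of $K$ contains a translate of $\frac12(K\cap N)$. Fubini's theorem now gives~\eqref{supermod}.

Replacing $K$ by $\rho K$, we may assume $\rho=1$. Let $U$ maximise $v_K$, and put $u:=\dim U$ and $M:=v_K(U)$. Fix a $\Q$-basis $\omega_1=1,\omega_2,\dots,\omega_D$ of $\kk$ made of algebraic integers, and let $h\ge1$ bound the absolute values of all their conjugates. Multiplication by $\omega_j$ sends $L$ into $L$ and $K$ into $hK$. Hence $v_K(\omega_jU)\ge h^{-u}M$.

Put $W_j:=\omega_1U+\cdots+\omega_jU$. Since $v_K\le M$, inequality~\eqref{supermod} gives $v_K(W_j)\ge(4^Dh)^{-u}v_K(W_{j-1})$ for $2\le j\le D$. The space $W_D$ comes from a $\kk$-subspace and has dimension at least $u$. So $\kappa:=(4^Dh)^D$ works.
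\end{proof}

\begin{proof}[Proof of Theorem~\ref{adelic}]
Let $a_1,\dots,a_{Dn}$ be the numbers attached to $K$. By~\eqref{legendre} and Lemma~\ref{saturate},
\[
\sum_{i=1}^{Dn}\log^+(\rho Ca_i)\le D\sum_{i=1}^n\log^+(\rho\kappa C\alpha_i)\qquad\text{for all }\rho>0.
\]
Integrate this by means of the identity $\log(1+x)=\int_0^\infty\log^+(\rho x)\,(1+\rho)^{-2}\,\mathrm d\rho$. Theorem~\ref{main} then gives the first assertion, with $C_\kk=\kappa C$.

Let $G$ have dimension $r$. By the definition of the adelic degree,
\[
\chi(\overline G)=\dg\overline G+\chi(\kk^r,|\cdot|_2).
\]
By the definition of the slopes, $\dg\overline G\le D\sum_{i\le r}\widehat\mu_i(\overline E)$. The volumes of the real and complex Euclidean balls give $\chi(\kk^r,|\cdot|_2)\le\frac D2\sum_{i\le r}\log(2\pi e/i)$. We may therefore take $\alpha_i=\sqrt{2\pi e/i}\;e^{\widehat\mu_i(\overline E)}$, which proves~\eqref{intro2}.
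\end{proof}

\section{Perspectives}
Theorem~\ref{adelic} applies to the space of sections of a metrised line bundle with its supremum norms, the example that motivates the non-Hermitian theory. Its constant depends neither on the variety nor on the line bundle, so no comparison with an $L^2$ norm is needed, and no passage to large tensor powers.

Several questions are not settled here. Our constants are very large, and we do not know the best value of $C$ in Theorem~\ref{main}. In particular, nothing above proves the conjecture raised in~\cite{RS} that $\Z^n$ maximises the theta function among sparse lattices. For Proposition~\ref{coarse}, the cube $[0,1]^n$ shows that $c_2\ge2$, and it is natural to ask whether $c_2=2$ is admissible. The two directions of Minkowski's theorem would then have the same constant. Finally, we do not know whether the order $\sqrt n$ in Corollary~\ref{dilate} is optimal.

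\section*{Appendix}
We prove Proposition~\ref{theta}. The argument combines the variational method of~\cite{RS} with an inequality of the same authors~\cite{RS2}.

For a Euclidean lattice, put $\vartheta(x):=\sum_{y\in L}e^{-\pi|x+y|^2}$ and $\theta(L):=\vartheta(0)$. The Poisson formula gives $\vartheta(x)\le\theta(L)$ and $\theta(L)=e^{\dg V}\theta(L^\vee)$, where $L^\vee$ is the dual lattice. The first of these facts, applied to the cosets of $L\cap U$, gives
\begin{equation}\label{subadd}
\theta(L)\le\theta(L\cap U)\,\theta(L/U).
\end{equation}
It also shows that a ball of radius $r$ contains at most $e^{\pi r^2}\theta(L)$ lattice points. Apply~\eqref{subadd} to a subspace $U$ of maximal degree, for which $L/U$ and $(L\cap U)^\vee$ are sparse. We see that it suffices to prove the following statement.

\medskip\noindent\textbf{Proposition.} \emph{A sparse lattice of rank $n$ satisfies $\theta(L)\le2^{n/2}$.}

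\begin{proof}
We use induction on $n$, the case $n=0$ being trivial. If some $U\ne0,V$ has degree $0$, then $L\cap U$ and $L/U$ are sparse, and~\eqref{subadd} concludes. In general, shrink the norm until some non-zero subspace has degree $0$. This increases $\theta$. It therefore remains to treat sparse lattices of covolume $1$.

These form a compact set, by Mahler's criterion. Let $L$ maximise $\theta$ on it. We may assume that every $U\ne0,V$ has negative degree. These degrees are bounded away from $0$, so $L$ is a local maximum of $\theta$ among all lattices of covolume $1$. Differentiating along traceless symmetric operators, we find a number $a>0$ such that
\begin{equation}\label{iso}
\frac{2\pi}{\theta(L)}\sum_{y\in L}\langle x,y\rangle^2e^{-\pi|y|^2}=a|x|^2\qquad\text{for all }x\in V.
\end{equation}
The function $f:=\vartheta/\theta(L)$ then has the expansion
\[
f(x)=1-\pi(1-a)|x|^2+\mathrm O(|x|^4).
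\]
Comparing with its Fourier series, we see that $L^\vee$ satisfies~\eqref{iso} with $1-a$ in place of $a$. We have $\theta(L^\vee)=\theta(L)$, and from here on only~\eqref{iso} and the covolume are used. So we may assume $a\ge\frac12$.

Put $\vartheta_2(x):=\sum_{y\in L}e^{-2\pi|x+y|^2}$. The parallelogram law gives Riemann's identity
\[
\vartheta(x+z)\,\vartheta(x-z)=\sum_{\epsilon\in\frac12L/L}\vartheta_2(x+\epsilon)\,\vartheta_2(z+\epsilon).
\]
Use it for the pairs $(x,0)$, $(x,x)$ and $(0,0)$. The Cauchy--Schwarz inequality then gives $f(x)^4\le f(2x)$. Hence
\[
f(x)\ge\lim_{j\to\infty}f(2^{-j}x)^{4^j}=e^{-\pi(1-a)|x|^2}.
\]
The translates by $L$ of the function $e^{-\pi|x|^2}/\vartheta(x)$ add up to $1$, so its integral over $V$ is $\covol(L)=1$. Therefore
\[
\theta(L)=\int_V\frac{e^{-\pi|x|^2}}{f(x)}\,\mathrm dx\le\int_Ve^{-\pi a|x|^2}\,\mathrm dx=a^{-n/2}\le2^{n/2}.\qedhere
\]
\end{proof}

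\end{document}
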